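\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage[margin=30truemm]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\WD}{\mathit{WD}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pair}[1]{\left\langle #1 \right\rangle}
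\newcommand{\tl}[1]{\tilde{#1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Local newforms in Arthur packets]
{Local newforms in Arthur packets of unramified odd unitary groups and endoscopic transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\allowdisplaybreaks
\begin{document}

\begin{abstract}
We prove that every local Arthur packet of an unramified odd unitary group, in any residue characteristic, contains a local newform that is unique up to scalars. We determine its level and the character of the member that contains it. The proof rests on a fundamental lemma for congruence subgroups whose coefficients are Hall polynomials evaluated at $-q$.
\end{abstract}

\maketitle

\section{Introduction}
A theory of \emph{local newforms} singles out a line in a representation of a $p$-adic group by means of a compact subgroup whose level is the conductor. The model is the theorem of Casselman \cite{C} and Jacquet--Piatetski-Shapiro--Shalika \cite{JPSS1} on generic representations of $\GL_N$. The later results closest to this paper are the following.
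\begin{itemize}
\item
After Miyauchi's work on $\U(2,1)$ \cite{M1}, Atobe--Oi--Yasuda \cite{AOY} found the newforms of tempered generic representations of unramified $\U_{2n+1}$ for $p>2$.
\item
Cheng \cite{Ch} extended their theorem to all generic representations and counted the oldforms. Atobe \cite{At} studied generic representations of even unitary groups.
\item
Roberts--Schmidt \cite{RS} treated $\mathrm{PGSp}_4$, including the non-generic representations that have paramodular vectors.
\item
Atobe--Kondo--Yasuda \cite{AKY} removed the genericity assumption for $\GL_N$ by allowing the level to be a partition.
\end{itemize}
The discrete automorphic spectrum of a unitary group is described by Arthur packets, and many of these contain no vector fixed by any of the groups of \cite{AOY}. We extend the main theorem of \cite{AOY} from tempered $L$-packets to all Arthur packets.
\vskip 10pt

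Let $E/F$ be an unramified quadratic extension of $p$-adic fields, where $p=2$ is allowed, and let $\varpi$ be a uniformizer of $F$. For a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_N\geq0)$, put $\varpi^\lambda=\diag(\varpi^{\lambda_1},\dots,\varpi^{\lambda_N})$ and
\begin{gather*}
\K_\lambda=\GL_N(\oo_E)\cap\bigl(1+\varpi^\lambda\M_N(\oo_E)\bigr),\\
H_\lambda=\{g\in\GL_N(E)\mid g\varpi^\lambda\,{}^t\overline{g}=\varpi^\lambda\},
\qquad
\K_{\lambda,H}=\K_\lambda\cap H_\lambda.
\end{gather*}
The groups $\K_\lambda$ are those of \cite{AKY}. If $N=2n+1$, a similitude identifies $H_\lambda$ with the quasi-split group $H=\U_{2n+1}$, uniquely up to inner automorphisms. For $\lambda=(m)$ we then recover the group $\K_{m,H}$ of \cite{AOY}. We write $\mu<\lambda$ if $\mu_j<\lambda_j$ for the \emph{last} index $j$ at which $\mu$ and $\lambda$ differ.

An \emph{Arthur parameter} for $\U_N$ is an $N$-dimensional representation
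\[
\psi=\bigoplus_i\phi_i\boxtimes S_{b_i}
\]
of $\WD_E\times\SL_2(\C)$ that is conjugate self-dual of sign $(-1)^{N-1}$. Here $\phi_i$ is irreducible and bounded on the Weil group, and $S_b$ is irreducible of dimension $b$. Denoting conductors by $c(\cdot)$, we define a partition $\lambda_\psi$ and two integers by
\begin{gather*}
(\lambda_\psi)_j=\sum_{b_i\geq j}c(\phi_i),\qquad d(\psi)=\sum_i\dim\phi_i,\\
a(\psi)=\sum_{\substack{b_i\text{ odd}\\ b_j\text{ even}}}\min(b_i,b_j)
\Bigl(c(\phi_i\otimes\phi_j^\vee)+c(\phi_i)\dim\phi_j+c(\phi_j)\dim\phi_i\Bigr).
\end{gather*}
The size $|\lambda_\psi|$ is the conductor of the $L$-parameter attached to $\psi$.

Let $\Pi_\psi$ be the Arthur packet of $\psi$ \cite{Mok}, counted with multiplicities. Each $\pi\in\Pi_\psi$ comes with a character $\pair{\cdot,\pi}$ of the component group $\Sc_\psi$. Any $s\in\Sc_\psi$ is represented by an involution, whose eigenspaces give a decomposition $\psi=\psi_1\oplus\psi_2$. When $N$ is odd, we number them so that $\dim\psi_2$ is even. Set
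\[
\eta_\psi(s)=(-1)^{a(\psi)-a(\psi_1)-a(\psi_2)}.
\]

\begin{thm}\label{main1}
Let $\psi$ be any Arthur parameter for $H=\U_{2n+1}$.
\begin{enumerate}
\item
We have
\[
\sum_{\pi\in\Pi_\psi}\dim(\pi^{\K_{\lambda,H}})=
\begin{cases}
0&\text{if $\lambda<\lambda_\psi$ or $|\lambda|<|\lambda_\psi|$},\\
1&\text{if $\lambda=\lambda_\psi$}.
\end{cases}
\]
A nonzero fixed vector of level $\lambda_\psi$ is called a \emph{local newform} of $\Pi_\psi$.
\item
The member $\pi$ containing the newform satisfies $\pair{\cdot,\pi}=\eta_\psi$.
\item
Let $k\geq0$ and $\lambda=\lambda_\psi+(k,0,\dots,0)$, and put $l=\lfloor(d(\psi)-1)/2\rfloor$. Then
\[
\sum_{\pi\in\Pi_\psi}\dim(\pi^{\K_{\lambda,H}})=
\begin{cases}
0&\text{if $d(\psi)$ is even and $k$ is odd},\\
\binom{\lfloor k/2\rfloor+l}{l}&\text{otherwise}.
\end{cases}
\]
Every $\pi$ contributing to this sum satisfies $\pair{s,\pi}=(-1)^{kd(\psi_2)}\eta_\psi(s)$.
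\end{enumerate}
\end{thm}

If $\psi=\phi$ is tempered, then $\lambda_\psi=(c(\phi))$, $l=n$, and the characters above are trivial. The trivial character corresponds to the unique generic member. So this case is \cite[Theorem 1.1]{AOY} together with Cheng's formula for tempered representations, now including $p=2$.

For non-tempered $\psi$, the newform can lie outside the associated $L$-packet. For instance, let $N=3$ and $\psi=\chi'\oplus(\chi\boxtimes S_2)$. The packet consists of a non-tempered and a supercuspidal representation \cite{Ro}, and $\lambda_\psi=(c(\chi)+c(\chi'),c(\chi))$. The newform belongs to the supercuspidal member exactly when $c(\chi)+c(\chi')+c(\chi/\chi')$ is odd.

The theorem is a statement about packets. Its analogue for an individual irreducible representation is false (Remark \ref{sharp}). Also, distinct members of a packet may share a character, and we do not decide among those with character $\eta_\psi$.
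\vskip 10pt

The idea of obtaining newforms from a twisted character identity is due to \cite{AOY}. For an Arthur packet, however, that identity computes only a signed sum of dimensions. To exclude cancellation we also need the transfer to the endoscopic groups $\U_{N_1}\times\U_{N_2}$.

Let $N$ be arbitrary, $G=\GL_N(E)$, $\theta(g)={}^t\overline{g}^{-1}$ and $\theta_\lambda=\varpi^\lambda\rtimes\theta\in\tl{G}=G\rtimes\theta$. Put
\[
\varphi_\lambda=\vol(\K_{\lambda,H})^{-1}\one_{\K_{\lambda,H}}\in C_c^\infty(H_\lambda),
\qquad
\tl\varphi_\lambda=\vol(\K_\lambda)^{-1}\one_{\K_\lambda\theta_\lambda}\in C_c^\infty(\tl{G}).
\]
Let $\varphi_\lambda^*$ be a function on the quasi-split group $\U_N$ with the same stable orbital integrals as $\varphi_\lambda$. Let $q$ be the order of the residue field of $F$, and let $g^\lambda_{\mu\nu}$ be the Hall polynomial.

\begin{thm}\label{main2}
Let $\lambda$ be a partition with at most $N$ parts.
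\begin{enumerate}
\item
The function $\varphi_\lambda^*$ is a transfer of $\tl\varphi_\lambda$.
\item
Let $N=N_1+N_2$. For the transfer factor \eqref{factor}, a transfer of $\varphi_\lambda$ to $\U_{N_1}\times\U_{N_2}$ is
\[
\sum_{\mu,\nu}(-1)^{|\nu|}g^\lambda_{\mu\nu}(-q)\,\varphi_\mu^*\otimes\varphi_\nu^*,
\]
where $\mu$ and $\nu$ have at most $N_1$ and $N_2$ parts, respectively.
\end{enumerate}
\end{thm}

Part (1) extends \cite[Theorem 1.2]{AOY}, and we deduce it from a theorem of Kottwitz \cite{K}. Part (2) reduces to an identity for pairs of spherical functions on hermitian matrices (Proposition \ref{key}). Leslie \cite{Le} proved such an identity by global methods when one function is the unit and the other lies in the Hecke submodule generated by the unit. Leslie--Xiao--Zhang \cite{LXZ} compared the stable orbital integrals of arbitrary pairs with orbital integrals on $\GL_N(F)$. We generate all pairs from the unit, using Waldspurger's theorem that transfer commutes with the Fourier transform.

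The remaining ingredient is the sign by which $\theta_\lambda$ acts on the newform of \cite{AKY}. We show that these newforms are test vectors for a branching law from $\GL_N$ to $\GL_{N-1}$, which expresses the sign as a product of root numbers.
\vskip 10pt

Section \ref{sec.orbital} proves Theorem \ref{main2} assuming Proposition \ref{key}, which is established in Section \ref{sec.spherical}. Section \ref{sec.sign} computes the twisted traces on $\GL_N(E)$, and Section \ref{sec.newforms} derives Theorem \ref{main1}. Appendix \ref{appA} contains a calculation of Fourier transforms.

\subsection*{Notation}
We write $\oo_E\supset\pp_E$ for the integers of $E$ and their maximal ideal, $\ord$ for the valuation, and $\omega=(-1)^{\ord}$. Fix $\xi$ with $\oo_E=\oo_F[\xi]$, so that $\xi-\overline\xi$ is a unit of trace zero. Let $\ee_F$ be a character of $F$ with conductor $\oo_F$, and put $\ee_E(x)=\ee_F((x-\overline{x})/(\xi-\overline\xi))$. Then $\ee_E$ has conductor $\oo_E$ and is trivial on $F$. Throughout,
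\[
t=-q^{-1},\qquad (t;t)_m=(1-t)(1-t^2)\cdots(1-t^m).
\]

Let $\Lambda_N$ be the set of weakly decreasing sequences in $\Z^N$. For $\lambda\in\Lambda_N$, put $|\lambda|=\sum\lambda_i$ and $n(\lambda)=\sum(i-1)\lambda_i$, and let $m_k(\lambda)$ be the number of entries equal to $k$. Let $\RR_N=\C[z_1^{\pm1},\dots,z_N^{\pm1}]^{\mathfrak{S}_N}$. As in \cite{Mac}, the elementary, Schur and Hall--Littlewood polynomials are denoted by $e_j$, $s_\lambda$ and $P_\lambda,Q_\lambda$. The last three are defined for all $\lambda\in\Lambda_N$ when needed by multiplying by powers of $e_N$; we use $Q_\lambda$ only for partitions.

\section{Orbital integrals and descent to hermitian matrices}\label{sec.orbital}
We express the orbital integrals in Theorem \ref{main2} as weighted counts of lattices, and we reduce part (2) to a statement on Lie algebras.

\subsection{Lattices and groups}
A hermitian $\oo_E$-lattice $L$ of rank $N$ has Gram matrix $\varpi^\lambda$ in a suitable basis, for a unique $\lambda\in\Lambda_N$ \cite[Section 7]{Jac}. We call $\lambda$ the \emph{type} of $L$. The sign $\epsilon(V)=(-1)^{|\lambda|}$ depends only on $V=L\otimes E$, and it distinguishes the two hermitian spaces $V_N^\pm$ of dimension $N$. We take $\U_N=\U(V_N^+)$.

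Let $\lambda$ be a partition. Then $H_\lambda$ is the unitary group of $E^N$ with Gram matrix $\varpi^{-\lambda}$. The lattice $L=\varpi^\lambda\oo_E^N$ has type $\lambda$, its dual is $L^\vee=\oo_E^N$, and
\[
\K_{\lambda,H}=\{g\in H_\lambda\mid(g-1)L^\vee\subset L\}.
\]
This is a normal subgroup of the stabilizer $\U(L)$ of $L$.

Let $\breve{F}\supset\breve\oo$ be the completed maximal unramified extension of $F$ and its integers. The group of $\breve{F}$-points of $H_\lambda$ is $\GL_N(\breve{F})$, with Frobenius $\sigma(g)=\varpi^\lambda\,{}^t\mathrm{Fr}(g)^{-1}\varpi^{-\lambda}$. Put $\mathfrak{a}=\varpi^\lambda\M_N(\breve\oo)$ and $\breve\K=\GL_N(\breve\oo)\cap(1+\mathfrak{a})$.

\begin{lem}\label{lang}
\begin{enumerate}
\item
The group $\breve\K$ is $\sigma$-stable, and $k\mapsto k^{-1}\sigma^i(k)$ maps it onto itself for $i=1,2$.
\item
We have $[\U(L):\K_{\lambda,H}]=q^{|\lambda|+2n(\lambda)}\prod_{k\geq1}(t;t)_{m_k(\lambda)}$.
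\end{enumerate}
\end{lem}
\begin{proof}
The map $X\mapsto\varpi^\lambda\,{}^t\mathrm{Fr}(X)\varpi^{-\lambda}$ preserves $\mathfrak{a}$. Hence $\sigma$ preserves $\breve\K$ and its normal subgroups $1+\varpi^j\mathfrak{a}$ for $j\geq1$. The first quotient of this filtration is an open subvariety of the affine space $\mathfrak{a}/\varpi\mathfrak{a}$, and the others are vector groups. All are connected, so Lang's theorem and completeness give (1).

Let $M=L^\vee/L$. The common stabilizer of $L$ and $L^\vee$ in $G$ maps onto $\mathrm{Aut}(M)$ with kernel $\K_\lambda$. By (1), $H^1(\pair{\theta_\lambda},\K_\lambda)$ is trivial. Therefore $\U(L)/\K_{\lambda,H}$ is the group of unitary elements of $\End(M)$. This ring has order $q^{2|\lambda|+4n(\lambda)}$, and its quotient by the radical $\mathfrak{r}$ is $\prod_{k\geq1}\M_{m_k(\lambda)}(\F_{q^2})$. Since the trace $\oo_E\to\oo_F$ is onto, lifting through the powers of $\mathfrak{r}$ shows that each unitary element of the quotient has $|\mathfrak{r}|^{1/2}$ unitary lifts. Now (2) follows from $|\U_m(\F_q)|=q^{m^2}(t;t)_m$.
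\end{proof}

\subsection{Transfer and base change}
All orbital integrals are taken at elements with separable characteristic polynomial. The measure on a centralizer gives volume $1$ to its maximal compact subgroup.

For the standard base change embedding, the twisted transfer factor is trivial \cite[Proposition 4.3]{Oi}. Thus $f\in C_c^\infty(\U_N)$ is a transfer of $\tl{f}\in C_c^\infty(\tl{G})$ if $SO_\gamma(f)=\sum O_{\tl\delta}(\tl{f})$ for all $\gamma$. The sum is over the $G$-classes of $\tl\delta$ such that $\tl\delta^2$ and $\gamma$ have the same characteristic polynomial.

\begin{proof}[Proof of Theorem \ref{main2} (1)]
We use the following theorem \cite[Section 1]{K}. Let $\mathbf{H}$ be a connected reductive $F$-group with simply connected derived group. Let $\breve\K\subset\mathbf{H}(\breve{F})$ be a bounded open subgroup with the properties in Lemma \ref{lang} (1). Then there is a bijection, compatible with the norm, between the twisted classes in $\mathbf{H}(E)$ meeting $\breve\K$ and the classes in $\mathbf{H}(F)$ meeting $\breve\K$. Under it, the orbital integrals of the normalized characteristic functions of $\breve\K\cap\mathbf{H}(E)$ and $\breve\K\cap\mathbf{H}(F)$ agree.

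For $\mathbf{H}=H_\lambda$, these two groups are $\K_\lambda$ and $\K_{\lambda,H}$. The Galois action on $\mathbf{H}(E)=G$ is conjugation by $\theta_\lambda$, and the norm of $\delta$ is $(\delta\theta_\lambda)^2$. Summing over the classes with a given characteristic polynomial gives the assertion.
\end{proof}

We regard $\U_{N_1}\times\U_{N_2}$ as an endoscopic group of $\U(V)$ through the $L$-embedding that twists the two factors by $\omega^{N_2}$ and $\omega^{N_1}$. Let $\gamma_i\in\U_{N_i}$ have characteristic polynomial $p_i$, and let $\gamma\in\U(V)$ have characteristic polynomial $p_1p_2$. For these unramified characters, \cite[Proposition 1.10]{W3} says that the transfer factor, including $\Delta_{IV}$, is a constant multiple of
\begin{equation}\label{factor}
\Delta((\gamma_1,\gamma_2),\gamma)=\epsilon(\ker p_2(\gamma))\,t^{r},
\qquad r=\ord\,\mathrm{Res}(p_1,p_2).
\end{equation}
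Multiplication by $\xi-\overline\xi$ identifies the Lie algebra of $\U(V)$ with the space $\mathfrak{h}(V)$ of self-adjoint operators. The transfer factor there is given by the same formula; see \cite[Section 1]{LN} and \cite[Section 2]{Le}.

\subsection{Counting lattices}
Let $A$ be an \'etale $E$-algebra of rank $N$ with an involution extending that of $E$. Consider pairs $(L,h)$, where $L$ is a lattice in $A$ and $h$ is a non-degenerate hermitian form on $A$ with $h(au,v)=h(u,\overline{a}v)$. The group $A^\times$ acts on these pairs, and the stabilizers are compact open subgroups of $A^1=\{a\mid a\overline{a}=1\}$. For an invariant function $\Phi$, put
\[
\int_A\Phi=\sum_{(L,h)\bmod A^\times}\frac{\Phi(L,h)}{\vol(\mathrm{Stab}(L,h))}.
\]
Given a decomposition $A=A_1\times A_2$ stable under the involution, we put $\int_A^\kappa\Phi=\int_A\epsilon(A_2,h)\Phi$.

Let $y$ be a generator of $A$ that is unitary (resp.\ self-adjoint). The $A^\times$-orbits of forms $h$ correspond to the conjugacy classes of unitary (resp.\ self-adjoint) operators on $V_N^+$ and $V_N^-$ with the characteristic polynomial of $y$. If $f$ is invariant under conjugation by $\U(L)$, then
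\begin{equation}\label{unfold}
\frac{O_y(f)}{\vol(\U(L))}=\sum_{g\in A^1\backslash\U(V)/\U(L)}\frac{f(g^{-1}yg)}{\vol(A^1\cap\U(gL))}.
\end{equation}
In this way, stable and $\kappa$-orbital integrals take the form $\int_A$ and $\int_A^\kappa$.

Suppose that $y=(y_1,y_2)$ is integral. Put $R=\oo_E[y]$ and $R_i=\oo_E[y_i]$. The integer $r$ in \eqref{factor} is the length of $(R_1\times R_2)/R$. Let $m(R)$ and $m^\kappa(R)$ be the values of $\int_A$ and $\int_A^\kappa$ on the characteristic function of the self-dual $R$-stable lattices.

\begin{lem}\label{unit}
We have $t^rm^\kappa(R)=m(R_1)m(R_2)$.
\end{lem}
\begin{proof}
An idempotent of $R$ fixed by the involution splits every pair $(L,h)$ being counted. So both sides are multiplicative under the corresponding decomposition of $R$. In particular, the lemma holds if $r=0$.

Let $y$ be unitary. Up to a constant depending only on $(N_1,N_2)$, the assertion is the fundamental lemma for the unit element. It holds for large $p$ by \cite{LN,Ngo,W2}, and hence for all $p$ by \cite{Ha}. To see that the constant is $1$, take $y_1\equiv1$ and $y_2\equiv\zeta$ in the hyperspecial subgroups, where $1\neq\zeta\in\U_1(\F_q)$. Then $r=0$ and both sides are nonzero.

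Let $y$ be self-adjoint. We may assume that $\oo_F[y]$ is local. If its residue degree is odd, then $y-\xi$ is a unit of $R$. The element $\gamma=(y-\xi)/(y-\overline\xi)$ is unitary and $\gamma-1$ is a unit, so $R=\oo_E[\gamma]$ and the previous case applies.

If the residue degree is even, then $R=R'\times\overline{R'}$ with the factors exchanged by the involution. All signs $\epsilon$ are $1$, and $m(R)$ is an orbital integral of $\one_{\M_{N/2}(\oo_E)}$. The assertion is then parabolic descent for $\mathfrak{gl}_{N/2}(E)$, whose Jacobian factor is $(q^{-2})^{r/2}=t^r$.
\end{proof}

\subsection{Descent}\label{sec.descent}
The polynomials
\[
u_\lambda=t^{n(\lambda)}P_\lambda(z;t),\qquad\lambda\in\Lambda_N,
\]
form a basis of $\RR_N$. Following Hironaka \cite{H2}, we identify $f=\sum f(\lambda)u_\lambda$ with the function taking the value $f(\lambda)$ on hermitian lattices, or invertible hermitian matrices, of type $\lambda$. Infinite sums are understood in the same way. By \cite[III.4, Example 1]{Mac}, the characteristic function of the integral matrices is
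\[
g_0=\prod_i(1-z_i)^{-1}.
\]

For a self-adjoint generator $x\in A^\times$, let $h_x(u,v)=h(xu,v)$ and define
\[
O_x(f,g)=\int_Af(L,h)\,g(L^\vee,h_x),
\]
where $L^\vee$ is the dual with respect to $h$. Define $O_x^\kappa(f,g)$ using $\int_A^\kappa$. For homogeneous $f$ and $g$, these vanish unless $\deg f+\deg g=\ord\det x$. Split the variables into $N_1$ variables $z'$ and $N_2$ variables $z''$, and put
\[
f^\pm=f(z',\pm z'')\in\RR_{N_1}\otimes\RR_{N_2}.
\]
The next proposition is proved in Section \ref{sec.spherical}.

\begin{prop}\label{key}
For all $f,g\in\RR_N$ and all $x=(x_1,x_2)$ as above,
\[
t^{r}O_x^\kappa(f,g)=(O_{x_1}\otimes O_{x_2})(f^-,g^+).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main2} (2)]
Let $\gamma=(\gamma_1,\gamma_2)$ be a unitary generator of $A$, and let $f$ be a symmetric polynomial. Let $m_\gamma(f)$ and $m_\gamma^\kappa(f)$ be the values of $\int_A$ and $\int_A^\kappa$ on the function that equals $f(L,h)$ if $(\gamma-1)L^\vee\subset L$ and $0$ otherwise. We claim that
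\begin{equation}\label{group}
t^rm_\gamma^\kappa(f)=(m_{\gamma_1}\otimes m_{\gamma_2})(f^-).
\end{equation}

The lattices that contribute satisfy $(\gamma-1)L^\vee\subset L\subset L^\vee$, so they are $\gamma$-stable. Hence both sides vanish unless $\gamma$ is integral. In that case write $\oo_E[\gamma]=R^0\times R^1$, where $\gamma-1$ is topologically nilpotent in $R^0$ and invertible in $R^1$. Each lattice splits orthogonally as $L^0\oplus L^1$, and $L^1$ is self-dual.

In $R^0$, the element $x=(\gamma-1)/(\xi\gamma-\overline\xi)$ is a self-adjoint generator and a unit multiple of $\gamma-1$. We may assume $\det(\gamma-1)\neq0$, because orbital integrals are locally constant on the regular set. The condition on $L^0$ says that $h_x$ is integral on its dual. Therefore
\[
m_\gamma^\kappa(f)=O_x^\kappa(f,g_0)\,m^\kappa(R^1),
\]
where the surplus variables of $f$ are set to $0$. The same decomposition holds for $\gamma_1$ and $\gamma_2$. Since $g_0^+=g_0\otimes g_0$, Proposition \ref{key} and Lemma \ref{unit} give \eqref{group}.

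By \eqref{unfold} and Lemma \ref{lang} (2), the orbital integrals of $\varphi_\lambda$ are obtained by taking for $f$ the polynomial
\[
f_\lambda=[\U(L):\K_{\lambda,H}]\,u_\lambda=q^{|\lambda|}t^{-n(\lambda)}Q_\lambda(z;t).
\]
By \cite[III.3 and III.5]{Mac},
\[
Q_\lambda(z',z'';t)=\sum_{\mu,\nu}t^{n(\lambda)-n(\mu)-n(\nu)}g^\lambda_{\mu\nu}(t^{-1})Q_\mu(z';t)Q_\nu(z'';t).
\]
Thus $f_\lambda^-=\sum(-1)^{|\nu|}g^\lambda_{\mu\nu}(-q)f_\mu\otimes f_\nu$, and \eqref{group} is the required identity.
\end{proof}

\section{Transfer of spherical functions on hermitian matrices}\label{sec.spherical}
We now prove Proposition \ref{key}. It is immediate if $N_1$ or $N_2$ is $0$, so we assume that both are positive.

\subsection{The Fourier transform}
Let $\mathfrak{h}_N=\mathfrak{h}(V_N^+)\sqcup\mathfrak{h}(V_N^-)$. We say that $\Phi\in C_c^\infty(\mathfrak{h}_N)$ \emph{matches} $\Phi'\in C_c^\infty(\mathfrak{h}_{N_1}\times\mathfrak{h}_{N_2})$ if
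\[
t^r\sum_x\epsilon(\ker p_2(x))O_x(\Phi)=\sum_{x_1,x_2}O_{(x_1,x_2)}(\Phi')
\]
whenever $p_1p_2$ is separable. Here $x$, $x_1$, $x_2$ run over the classes with characteristic polynomials $p_1p_2$, $p_1$, $p_2$. By local constancy it suffices to consider invertible $x$.

On $\mathfrak{h}(V)$, let $\widehat\Phi$ be the Fourier transform for $\ee_F(\tr(xy))$ and the self-dual measure. Put $\FF\Phi=\epsilon(V)^{N-1}\widehat\Phi$.

\begin{lem}\label{wald}
If $\Phi$ matches $\Phi'$, then $\FF\Phi$ matches $(\FF\otimes\FF)\Phi'$.
\end{lem}
\begin{proof}
By \cite{W1} and \cite{Ngo,W2}, endoscopic transfer exists for Lie algebras over every $p$-adic field. Moreover, it commutes with the Fourier transforms once each is multiplied by the Weil index of its quadratic form.

If $V$ has Gram matrix $\varpi^\alpha$, then $\tr(x^2)/2$ is the sum of $N$ forms $x_{ii}^2/2$ and the forms $\varpi^{\alpha_i-\alpha_j}x_{ij}\overline{x}_{ij}$ for $i<j$. Its Weil index is therefore $\gamma_0^N\epsilon(V)^{N-1}$, with $\gamma_0$ independent of $V$ and $N$. So transfer commutes with $\FF$.

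Transfer the two components of $\Phi$ to the Lie algebra of $\U_{N_1}\times\U_{N_2}$ and add them. Do the same with the four components of $\Phi'$. The two sums have equal stable orbital integrals. By the quoted theorem so do their Fourier transforms, which is the assertion.
\end{proof}

For $\alpha\in\Lambda_N$, fix a lattice $L_\alpha$ of type $\alpha$ in $V_N^\pm$. For $f,g\in\RR_N$, define $\Phi_{f,g}\in C_c^\infty(\mathfrak{h}_N)$ by
\[
\Phi_{f,g}(x)=\sum_\alpha f(\alpha)\vol(\U(L_\alpha))^{-1}g(L_\alpha^\vee,h_x).
\]
Each term is supported on the invertible operators of the space containing $L_\alpha$. By \eqref{unfold}, Proposition \ref{key} for $(f,g)$ says that $\Phi_{f,g}$ matches $\Phi_{f^-,g^+}$.

Put
\[
\beta_N=-t^N,\qquad\Omega(z)=\prod_{i=1}^N\frac{1-z_i}{1-q^{-1}z_i^{-1}},
\]
where the denominators are expanded in powers of $z_i^{-1}$.

\begin{lem}\label{invert}
For invertible $x$, we have $\FF\Phi_{f,g}(x^{-1})=\beta_N^{\ord\det x}\,\Phi_{f,g\Omega}(x)$.
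\end{lem}
\begin{proof}
Use a basis of $L_\alpha$ with Gram matrix $\varpi^\alpha$. The Gram matrices of $h_x$ on $L_\alpha^\vee$ and on $L_\alpha$ are $X(x)=x\varpi^{-\alpha}$ and $Y(x)=\varpi^\alpha x$. We have $\tr(xy)=\tr(X(x)Y(y))$ and $Y(x^{-1})=X(x)^{-1}$. Since $dY=q^{-2N|\alpha|}dX$, the self-dual measure is $q^{-N|\alpha|}dX$.

Hence $\FF$ sends $g(X(\cdot))$ to a function whose value at $x^{-1}$ is
\[
\bigl((-1)^{N-1}q^{-N}\bigr)^{|\alpha|}\,\widehat{g}(X(x)^{-1})=\beta_N^{|\alpha|}\,\widehat{g}(X(x)^{-1}).
\]
By Proposition \ref{fourier}, $\widehat{g}(X^{-1})=\beta_N^{\ord\det X}(g\Omega)(X)$. Finally, $|\alpha|+\ord\det X(x)=\ord\det x$.
\end{proof}

\subsection{Generating all pairs}
\begin{proof}[Proof of Proposition \ref{key}]
Call a pair $(f,g)$ of homogeneous elements \emph{good} if the proposition holds for it. Write $\delta_i=\ord\det x_i$.

First, $(1,1)$ is good. Both sides vanish unless $x$ is integral with unit determinant, and in that case the identity is Lemma \ref{unit}.

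Second, if $(f,g)$ is good, then so is $(g,f)$. Indeed, $(L,h)\mapsto(L^\vee,h_x)$ is an $A^\times$-equivariant bijection that exchanges the two types in the definition of $O_x$. It multiplies $\epsilon(A_2,h)$ by $(-1)^{\delta_2}$. Thus $O_{x_1}$ and $O_{x_2}$ are symmetric, and
\[
t^rO_x^\kappa(g,f)=(-1)^{\delta_2}(O_{x_1}\otimes O_{x_2})(g^+,f^-)=(O_{x_1}\otimes O_{x_2})(g^-,f^+).
\]
The last equality holds because only terms of total degree $\delta_2$ in $z''$ contribute.

Third, if $(f,g)$ is good, then so is $(f,ge_N^{\pm1})$. For this, replace $x$ by $\varpi^{\pm1}x$ and $g$ by $u_{(1^N)}^{\pm1}g$. The integral $O_x^\kappa$ is unchanged and $r$ changes by $\pm N_1N_2$, while $u_{(1^N)}^+=t^{N_1N_2}u_{(1^{N_1})}\otimes u_{(1^{N_2})}$.

Fourth, let $(f,g)$ be good, and evaluate the matching of Lemma \ref{wald} at $x^{-1}$. Inversion replaces $r$ by $r-N_2\delta_1-N_1\delta_2$. By Lemma \ref{invert},
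\[
t^{r-N_2\delta_1-N_1\delta_2}\beta_N^{\delta_1+\delta_2}O_x^\kappa(f,g\Omega)
=\beta_{N_1}^{\delta_1}\beta_{N_2}^{\delta_2}(O_{x_1}\otimes O_{x_2})(f^-,(g\Omega)^+).
\]
The factors depending on $\delta_1$ and $\delta_2$ cancel. Separating the values of $\ord\det x$, we find that $(f,g\Omega_k)$ is good for every homogeneous component $\Omega_k$ of $\Omega$.

Now
\[
\Omega=(-1)^Ne_N\exp\Bigl(\sum_{k\geq1}\frac{q^{-k}-1}{k}\sum_iz_i^{-k}\Bigr),
\]
so the $\Omega_k$ and $e_N^{\pm1}$ generate the algebra $\RR_N$. Starting from $(1,1)$, we conclude in turn that $(1,f)$, $(f,1)$ and $(f,g)$ are good for all homogeneous $f$ and $g$.
\end{proof}

\section{The involution on newforms for general linear groups}\label{sec.sign}
In this section $N\geq1$ is arbitrary, and $\psi=\bigoplus\phi_i\boxtimes S_{b_i}$ is an Arthur parameter for $\U_N$. Let $\tau=\tau_\psi$ be the corresponding irreducible unitary representation of $G$, a product of Speh representations. Its central character is trivial on $F^\times$.

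\subsection{Twisted traces}
Realize the standard module of $\tau$ in its $\ee_E$-Whittaker model \cite{JS}. Let $\theta$ act by
\begin{equation}\label{theta}
(\theta W)(g)=W(w_N\theta(g)),
\end{equation}
where $w_N$ is the antidiagonal permutation matrix. This action passes to the quotient $\tau$. It is unchanged if $\ee_E$ is replaced by $\ee_E^{-1}$.

This is the normalization of \cite[Section 3.2]{Mok}. Indeed, $w_N\rtimes\theta$ fixes the functional $W\mapsto W(1)$. Moreover, conjugation by a diagonal matrix of powers of $\xi-\overline\xi$ carries the pinned involution and its Whittaker datum to $w_N\rtimes\theta$ and ours.

Put
\[
T_\psi(\lambda)=\tr\,\tau(\tl\varphi_\lambda)=\tr(\theta_\lambda;\tau^{\K_\lambda}),
\qquad
Z_d(y)=\prod_{i=0}^{d-1}\frac{1}{1-(-1)^iy}.
\]

\begin{thm}\label{trace}
We have $T_\psi(\lambda)=0$ if $\lambda<\lambda_\psi$ or $|\lambda|<|\lambda_\psi|$. Moreover,
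\[
\sum_{k\geq0}T_\psi(\lambda_\psi+(k))\,y^k=(-1)^{(N-1)|\lambda_\psi|+a(\psi)}Z_{d(\psi)}(y).
\]
\end{thm}

Write $d=d(\psi)$ and $\psi^-=\bigoplus\phi_i\boxtimes S_{b_i-1}$, and let $\tau^-$ be the representation of $\GL_{N-d}(E)$ attached to $\psi^-$. Let $\tau^{(k)}$ denote the $k$-th Bernstein--Zelevinsky derivative. The nonzero derivatives of a Speh representation are obtained by shortening its highest Langlands segment from below \cite[Theorem 14]{LM}. By the Leibniz rule, we get two facts.
\begin{enumerate}
\item[(D1)]
The highest derivative of $\tau$ is $\tau^{(d)}=|\det|^{-1/2}\tau^-$.
\item[(D2)]
Let $\rho$ be an irreducible subquotient of $|\det|^{1/2}\tau^{(k)}$ with $k<d$. Its cuspidal support consists of that of $\tau^-$ and further elements, at least one of which has positive exponent.
\end{enumerate}
By (D1), the entries of $\lambda_\psi$ are the successive differences of the conductors of the iterated highest derivatives of $\tau$. Hence \cite[Theorem 1.1]{AKY}, where partitions are written in increasing order, states that
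\begin{equation}\label{aky}
\dim(\tau^{\K_\lambda})=
\begin{cases}
0&\text{if $\lambda<\lambda_\psi$ or $|\lambda|<|\lambda_\psi|$},\\
1&\text{if $\lambda=\lambda_\psi$}.
\end{cases}
\end{equation}
The same holds for $\tau^-$ and $\lambda_{\psi^-}$. This proves the first assertion of Theorem \ref{trace}. It also shows that $w(\psi)=T_\psi(\lambda_\psi)$ is a sign, since $\theta_\lambda^2=1$. The theorem is clear for $N=1$, so we assume $N\geq2$.

\subsection{Restriction to $\GL_{N-1}$}
From now on in this section, $\lambda=\lambda_\psi$ and $\lambda^-=(\lambda_2,\dots,\lambda_N)=\lambda_{\psi^-}$. Embed $G'=\GL_{N-1}(E)$ in the upper left corner of $G$. Put $K'=\K_{\lambda^-}\subset G'$, $L'=\varpi^{\lambda^-}\oo_E^{N-1}$ and
\[
\NN=\tau^{K'}.
\]
Conjugate $\K_{\lambda+(k)}$ and $\theta_{\lambda+(k)}$ by the permutation that moves the first coordinate to the last place. Call the results $K(k)$ and $\theta(k)$, so that $\theta(k)=\diag(\varpi^{\lambda^-},\varpi^{\lambda_1+k})\rtimes\theta$. Let
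\[
U^+=\left\{\begin{pmatrix}1&y\\0&1\end{pmatrix}\;\middle|\;y\in L'\right\},
\qquad U_k^-=\theta(k)U^+\theta(k)^{-1}.
\]
If $\lambda_1+k>0$, then
\begin{equation}\label{iwahori}
K(k)=U^+\cdot\bigl(K'\times(1+\pp_E^{\lambda_1+k})\bigr)\cdot U_k^-.
\end{equation}
In all cases, $K(k)$ is generated by $K'$, $U^+$, $U_k^-$ and scalars in $\K_\lambda$. These scalars act trivially on $\tau$. So $\tau^{K(k)}$ consists of the vectors in $\NN$ fixed by $U^+$ and $U_k^-$. Let $v$ span $\tau^{K(0)}$.

Let $\WW_m$ be the space of smooth $\ee_E$-Whittaker functions on $\GL_m(E)$. Let $\WW_m^c$ be the subspace of those compactly supported modulo the maximal unipotent subgroup. By \cite[Section 3]{BZ} and (D1), $\tau|_{G'}$ has a filtration with graded pieces $|\det|^{1/2}\tau^{(k)}\times\WW_{k-1}^c$ for $1\leq k\leq d$. The piece with $k=d$ is a subrepresentation. Every nonzero subrepresentation of $\tau$ for the mirabolic subgroup has nonzero $d$-th derivative \cite[Corollary 6.8]{Z}. Hence the natural map to the full induction is injective, and
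\begin{equation}\label{kirillov}
\tau^-\times\WW_{d-1}^c\subset\tau|_{G'}\subset\tau^-\times\WW_{d-1}.
\end{equation}
View the last space as a space of $\tau^-$-valued functions of $g\in G'$. If $d\geq2$, the unipotent matrix with last column $y$ acts as multiplication by $\ee_E((gy)_{N-1})$. If $d=1$, it acts trivially.

\begin{lem}\label{mackey}
For every smooth representation $Y$ of $\GL_{d-1}(E)$, evaluation at $1$ and the newform of $\tau^-$ give an isomorphism $(\tau^-\times Y)^{K'}\cong Y^{\GL_{d-1}(\oo_E)}$.
\end{lem}
\begin{proof}
This is an instance of the Mackey decomposition in \cite{AKY}. The relevant double cosets are the $K'$-orbits of direct summands $S\subset\oo_E^{N-1}$ of rank $N-d$. Let $\mu$ be the type of the finite module $S/(S\cap L')$, which embeds in $M'=\oo_E^{N-1}/L'$. Extending automorphisms of $S$ by the identity on a complement, we see that the value of a $K'$-fixed function at $S$ is fixed by a conjugate of $\K_\mu\times1$. By \eqref{aky}, it vanishes unless $|\mu|\geq|\lambda^-|$, that is, unless $S$ maps onto $M'$.

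Such an $S$ has a complement inside $L'$, and any two surjections from $\oo_E^{N-d}$ onto $M'$ are isomorphic. So these $S$ form one orbit. It contains the standard summand, because $\lambda^-$ has at most $N-d$ nonzero entries. The stabilizer of the standard summand has image $\K_{\lambda^-}\times\GL_{d-1}(\oo_E)$ in the Levi subgroup.
\end{proof}

Let $\RR=\RR_{d-1}$, with variables $X=(X_1,\dots,X_{d-1})$. We identify a spherical $W\in\WW_{d-1}$ with the formal sum
\[
\sum_{\alpha\in\Lambda_{d-1}}a_\alpha s_\alpha(X),\qquad a_\alpha=\delta_B^{-1/2}(\varpi^\alpha)W(\varpi^\alpha),
\]
where $\delta_B$ is the modulus character of the Borel subgroup. By \eqref{kirillov} and Lemma \ref{mackey}, $\NN$ becomes a space of such sums, and the $K'$-fixed vectors of $\tau^-\times\WW_{d-1}^c$ form $\RR\subset\NN$. Averaging over $U^+$ is the truncation $u\mapsto[u]_+$ that deletes the terms with $\alpha_{d-1}<0$. By smoothness, $\alpha_{d-1}$ is bounded below in each $u\in\NN$. Thus $\NN$ lies in the integral domain $\C[[X]][e_{d-1}^{-1}]$.

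For $x\in(\C^\times)^{d-1}$, let $\sigma_x=\chi_1\times\dots\times\chi_{d-1}$, where $\chi_j$ is unramified with $\chi_j(\varpi^{-1})=x_j$. For an element $\mathfrak{z}$ of the Bernstein center \cite{BD} of $G'$, let $\mathfrak{z}^\flat(x)$ be its value on $\tau^-\times\sigma_x$. The center is compatible with parabolic induction. So Shintani's formula for the Hecke operators \cite{Sh} shows that $\mathfrak{z}$ acts on $\NN$ as multiplication by $\mathfrak{z}^\flat\in\RR$.

The map $\mathfrak{z}\mapsto\mathfrak{z}^\flat$ is onto $\RR$. Indeed, for $k\in\Z$, summing $\chi(\varpi)^{-k}$ over the unramified characters $\chi$ in a cuspidal support defines an element of the center. Its image is $\sum_jX_j^k$ plus a constant. Hence $\NN$ is an $\RR$-module. Since $\tau^-$ is conjugate self-dual,
\begin{equation}\label{semilinear}
\theta(k)(f(X)u)=f(X^{-1})\,\theta(k)u\qquad(f\in\RR,\ u\in\NN).
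\end{equation}

\begin{lem}\label{localize}
There is a finite set $\Xi$ of complex numbers of absolute value $>1$ with the following property. If no $x_j$ lies in $\Xi$, then some $\mathfrak{z}$ satisfies $\mathfrak{z}^\flat(x)=1$ and $\mathfrak{z}\tau\subset\tau^-\times\WW_{d-1}^c$.
\end{lem}
\begin{proof}
For each $\rho$ as in (D2), choose an additional element of positive exponent. Let $\Xi$ consist of the values at $\varpi^{-1}$ of those chosen elements that are unramified characters. The cuspidal supports for $G'$ that contain the support of $\rho$ form a closed subset of the Bernstein variety. This subset misses the support of $\tau^-\times\sigma_x$. Choose $\mathfrak{z}_\rho$ vanishing on it with $\mathfrak{z}_\rho^\flat(x)=1$. Then $\mathfrak{z}_\rho$ kills $\rho\times\WW_{k-1}^c$. The product of the $\mathfrak{z}_\rho$, taken with multiplicities, has the required properties.
\end{proof}

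\subsection{Newforms as test vectors}
Set
\[
\psi'=\psi^-\oplus(\omega^N)^{\oplus(d-1)}.
\]
This is an Arthur parameter for $\U_{N-1}$, and $\lambda_{\psi'}=\lambda^-$.

\begin{prop}\label{test}
\begin{enumerate}
\item
The $\RR$-module $\NN$ is free with basis $v$.
\item
There is a $G'$-homomorphism $\tau\to\tau_{\psi'}$ that does not kill $v$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that, after rescaling $v$,
\begin{equation}\label{cauchy}
Dv=1\quad\text{for a polynomial of the form }D=\prod_{i,j}(1-y_iX_j).
\end{equation}
For generic $\tau$ this is known; compare \cite{M2}. Write $v=\sum a_\alpha s_\alpha$. Only partitions $\alpha$ occur, since $v$ is fixed by $U^+$. By the Cauchy identity, it suffices to find $y$ with $a_\alpha=a_0s_\alpha(y)$.

Suppose that $\lambda_1>0$, and let $f$ be a symmetric polynomial. Then $f(X)v$ is fixed by $U^+$. By \eqref{semilinear}, $f(X^{-1})v$ is fixed by $U_0^-$. By \eqref{iwahori}, its average over $U^+$ equals its average over $K(0)$. Hence
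\[
[f(X^{-1})v]_+=\ell(f)v
\]
for a scalar $\ell(f)$. Multiplication by $f(X^{-1})$ preserves the kernel of $[\,\cdot\,]_+$, so $\ell$ is an algebra homomorphism. Thus $\ell(f)=f(y)$ for some $y\in\C^{d-1}$. Taking $f=s_\alpha$ and comparing the coefficients of $s_0$ gives $a_\alpha=a_0s_\alpha(y)$.

Suppose that $\lambda=0$. The second map in \eqref{kirillov} is obtained, up to a twist, by restricting functions under the natural $G$-map $\tau\to\tau^{(d)}\times\WW_d$. The spherical vector $v$ gives a spherical $W\in\WW_d$. As above, the Bernstein center of $G$ acts on $W$ through the whole spherical Hecke algebra of $\GL_d(E)$. Hence $W$ is a Hecke eigenfunction, and \cite{Sh} gives $a_\alpha=a_0s_\alpha(y)$ with $y\in\C^d$. This proves \eqref{cauchy}.

We prove (1). Let $u\in\NN$, and take $x$ and $\mathfrak{z}$ as in Lemma \ref{localize}. Then $\mathfrak{z}^\flat u\in\RR\subset\RR v$. So $u=fv$ for a symmetric rational function $f$ whose polar divisor on the torus lies in the hyperplanes $X_j\in\Xi$. Applying this to $\theta(0)u=w(\psi)f(X^{-1})v$, we see that the polar divisor also lies in the hyperplanes $X_j^{-1}\in\Xi$. The two families have no common member. Therefore $f\in\RR$.

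For (2), take $x_j=(-1)^N$ for all $j$, so that $\tau^-\times\sigma_x=\tau_{\psi'}$. The representation $\sigma_x$ is irreducible and generic, hence a quotient of $\WW_{d-1}^c$. On spherical vectors, the quotient map is evaluation at $x$ up to a nonzero scalar. Consider
\[
\tau\xrightarrow{\ \mathfrak{z}\ }\tau^-\times\WW_{d-1}^c\longrightarrow\tau_{\psi'}
\]
with $\mathfrak{z}$ as in Lemma \ref{localize}. It sends $v$ to the value at $x$ of $\mathfrak{z}^\flat v\in\RR$. By \eqref{cauchy}, this value multiplied by $D(x)$ is $\mathfrak{z}^\flat(x)=1$. So it is nonzero.
\end{proof}

\subsection{The sign}
As in the study of the Gan--Gross--Prasad conjecture \cite{BP}, we use the fact that $\theta$ acts on an invariant pairing by a root number.

\begin{prop}\label{sign}
We have $w(\psi)=(-1)^{(N-1)|\lambda_\psi|+a(\psi)}$.
\end{prop}
\begin{proof}
Let $\tau'=\tau_{\psi'}^\vee$, which has parameter $\psi'^\vee$, and let $v'$ span $\tau'^{K'}$. By Proposition \ref{test} (2), there is a $G'$-invariant pairing $B$ on $\tau\times\tau'$ with $B(v,v')\neq0$.

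Pull $B$ back to the standard modules. Chan \cite{Chan} proved that the $G'$-invariant pairings between standard modules of $G$ and $G'$ form a one-dimensional space. So $B$ is a multiple of the nonzero pairing
\[
(W,W')\longmapsto\left.\frac{\Psi(s,W,W')}{L(s,\tau\times\tau')}\right|_{s=1/2},
\]
where $\Psi$ is the Rankin--Selberg integral. The functional equation \cite[(2.7) and (9.4)]{JPSS2}, together with \eqref{theta} and the change of variables $g\mapsto\overline{g}$, gives
\[
B(\theta u,\theta u')=\ep(1/2,\tau\times\tau',\ee_E)B(u,u').
\]
Here we used that both central characters are trivial on $F^\times$. For the same reason, $B$ is invariant under $\diag(1,\dots,1,\varpi)$ acting on the first variable. Evaluating $B(\theta(0)v,\theta_{\lambda^-}v')$ therefore gives
\[
w(\psi)w(\psi'^\vee)=\ep(1/2,\tau\times\tau',\ee_E).
\]

The tensor product of the two $L$-parameters becomes conjugate orthogonal after twisting by $\omega$, and then it has root number $1$ by \cite[Proposition 5.2 (2)]{GGP}. So the right-hand side is $(-1)^{c}$, where $c$ is the conductor
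\[
c=\sum_{i,j}b_i(b_j-1)c(\phi_i\otimes\phi_j^\vee)+(d-1)|\lambda_\psi|.
\]

Let $c_o$ and $d_o$ be the sums of $c(\phi_i)$ and of $\dim\phi_i$ over the $i$ with $b_i$ odd. Define $c_e$ and $d_e$ likewise for even $b_i$. Let $C$ be the sum of $c(\phi_i\otimes\phi_j^\vee)$ over $b_i$ odd and $b_j$ even. Modulo $2$,
\begin{gather*}
N\equiv d_o,\qquad|\lambda_\psi|\equiv c_o,\qquad|\lambda^-|\equiv c_e,\qquad c\equiv C+(d_o+d_e-1)c_o,\\
a(\psi)-a(\psi'^\vee)\equiv C+c_od_e+c_ed_o.
\end{gather*}
For the last congruence, each $\min(b_i,b_j)$ drops by one, and the summands $\omega^N$ contribute even numbers. It follows that
\[
(N-1)|\lambda_\psi|+a(\psi)\equiv(N-2)|\lambda^-|+a(\psi'^\vee)+c.
\]
The proposition follows by induction on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
The rest extends the description of oldforms by Reeder \cite{Re} and its use in \cite{Ch}. Up to a scalar in $F^\times$, the element $\theta(k)$ is the product of the central element $\varpi^{-k}$ of $G'$ and $\theta(0)$. Since $\psi^-$ has sign $(-1)^N$ and dimension $N-d$, the central character of $\tau^-$ takes the value $(-1)^{N(d-1)}$ at $\varpi$. Hence
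\[
\theta(k)(fv)=w(\psi)(-1)^{N(d-1)k}\,e_{d-1}^k\,f(X^{-1})v.
\]

By \eqref{cauchy}, $fv$ is fixed by $U^+$ if and only if $f$ is a polynomial. By Proposition \ref{test} (1), $\tau^{K(k)}$ therefore consists of the $fv$ with $f$ a symmetric polynomial of degree at most $k$ in each variable. A basis is given by the vectors $e_{i_1}\cdots e_{i_k}v$, indexed by the multisets of size $k$ in $\{0,\dots,d-1\}$.

Apart from the displayed sign, $\theta(k)$ permutes this basis by $i\mapsto d-1-i$. The generating function of the fixed multisets is $Z_d(y)$. If $(d-1)k$ is odd there is no fixed multiset, so the factor $(-1)^{N(d-1)k}$ can be dropped. Proposition \ref{sign} completes the proof.
\end{proof}

\section{Arthur packets and local newforms}\label{sec.newforms}
We combine Theorems \ref{main2} and \ref{trace} through the endoscopic character relations.

\subsection{Character relations}
Like \cite{AOY}, we rely on Mok's classification; see \cite{AGIKMS} for the results on which it depends. Let $s_\psi\in\Sc_\psi$ be the element acting on $\phi_i\boxtimes S_{b_i}$ by $(-1)^{b_i-1}$.

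\begin{thm}[{\cite[Theorems 2.5.1 and 3.2.1]{Mok}}]\label{mok}
Let $\psi$ be an Arthur parameter for $\U_N$. There is a stable distribution $S\Theta_\psi$ on $\U_N$ with $S\Theta_\psi(f)=\tr\,\tau_\psi(\tl{f})$ whenever $f$ is a transfer of $\tl{f}$. If $s\in\Sc_\psi$ gives $\psi=\psi_1\oplus\psi_2$ with $\dim\psi_i=N_i$, then
\[
\sum_{\pi\in\Pi_\psi}\pair{s_\psi s,\pi}\tr\,\pi(f)
=(S\Theta_{\psi_1\omega^{N_2}}\otimes S\Theta_{\psi_2\omega^{N_1}})(f'),
\]
where $f'$ is a Whittaker-normalized transfer of $f$ to $\U_{N_1}\times\U_{N_2}$. If $\pi$ is unramified, then $\pair{\cdot,\pi}=1$.
\end{thm}

Let $N=2n+1$ and let $N_2$ be even. Then \eqref{factor} is unchanged when the hermitian form is rescaled, so it defines the same function on every $H_\lambda\cong H$. The Whittaker-normalized factor is $\zeta\Delta$ for a constant $\zeta$ depending only on $(N_1,N_2)$. Taking $f=\varphi_\lambda$ and using Theorem \ref{main2}, we obtain
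\begin{equation}\label{master}
\sum_{\pi\in\Pi_\psi}\pair{s_\psi s,\pi}\dim(\pi^{\K_{\lambda,H}})
=\zeta\sum_{\mu,\nu}(-1)^{|\nu|}g^\lambda_{\mu\nu}(-q)\,T_{\psi_1}(\mu)\,T_{\psi_2\omega}(\nu).
\end{equation}
For $N_2=0$, the right-hand side means $T_\psi(\lambda)$.

In fact $\zeta=1$. To see this, let $\psi$ be trivial and $\lambda=0$. By the last assertion of Theorem \ref{mok}, the left-hand side does not depend on $s$. By Theorem \ref{trace}, it equals $1$ for $N_2=0$, while the right-hand side equals $\zeta$.

\subsection{Newforms and oldforms}
\begin{proof}[Proof of Theorem \ref{main1}]
By \cite[II (4.3)]{Mac}, $g^\lambda_{\mu\nu}$ vanishes when the Littlewood--Richardson coefficient does, and $g^{\mu+\nu}_{\mu\nu}=1$. So in a nonzero term of \eqref{master}, $\mu+\nu$ has the same size as $\lambda$ and dominates it. The tail sums of $\lambda$ are then at least those of $\mu+\nu$, which gives $\lambda\geq\mu+\nu$ in our order.

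By Theorem \ref{trace}, a nonzero term also has $\mu\geq\lambda_{\psi_1}$ and $\nu\geq\lambda_{\psi_2}$, with the same inequalities for sizes. Our order is compatible with addition, and $\lambda_{\psi_1}+\lambda_{\psi_2}=\lambda_\psi$. Hence \eqref{master} vanishes if $\lambda<\lambda_\psi$ or $|\lambda|<|\lambda_\psi|$. For $s=s_\psi$ the left-hand side has no signs, and we get the vanishing in (1).

Now let $\lambda=\lambda_\psi+(k)$. Deleting the first entries in the inequalities above forces $\mu$ and $\nu$ to agree with $\lambda_{\psi_1}$ and $\lambda_{\psi_2}$ from the second entry on. Thus the only terms are
\[
\mu=\lambda_{\psi_1}+(k_1),\qquad\nu=\lambda_{\psi_2}+(k_2),\qquad k_1+k_2=k,\quad k_i\geq0,
\]
and for these $g^\lambda_{\mu\nu}=1$. Write $d=d(\psi)$ and $d_i=d(\psi_i)$. Twisting by $\omega$ does not change $\lambda_{\psi_2}$, $d_2$ or $a(\psi_2)$. Since $N_1$ is odd and $N_2$ is even, Theorem \ref{trace} gives
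\begin{align}
\sum_{k\geq0}y^k\sum_{\pi\in\Pi_\psi}\pair{s_\psi s,\pi}\dim(\pi^{\K_{\lambda_\psi+(k),H}})
&=(-1)^{a(\psi_1)+a(\psi_2)}Z_{d_1}(y)Z_{d_2}(-y)\notag\\
&=(-1)^{a(\psi_1)+a(\psi_2)}Z_d((-1)^{d_2}y).\label{series}
\end{align}

Take $s=s_\psi$. Then $\psi_1$ and $\psi_2$ collect the summands with odd and even $b_i$, respectively. So $a(\psi_1)=a(\psi_2)=0$ and $d_1$ is odd, and \eqref{series} equals $Z_d(y)$. This series is $(1+y)(1-y^2)^{-l-1}$ for odd $d$ and $(1-y^2)^{-l-1}$ for even $d$. This proves the rest of (1) and the dimension formula in (3).

For any $s$, the coefficient of $y^k$ in \eqref{series} has absolute value equal to the total dimension. So no cancellation occurs, and every contributing $\pi$ satisfies
\[
\pair{s_\psi s,\pi}=(-1)^{a(\psi_1)+a(\psi_2)+kd_2}.
\]
The case $s=1$ reads $\pair{s_\psi,\pi}=(-1)^{a(\psi)}$. Dividing, we obtain $\pair{s,\pi}=(-1)^{kd_2}\eta_\psi(s)$. This proves (2) and the rest of (3).
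\end{proof}

\begin{rem}\label{sharp}
Unlike for $\GL_N$, an irreducible representation of $H$ need not have a fixed vector of any level $\lambda$ whose size is its conductor. Let $n\geq1$, and let $\phi$ be the tempered parameter formed by $2n-1$ trivial characters and the parameter of the $\omega$-twisted Steinberg representation of $\GL_2(E)$. Then $c(\phi)=1$ and $\Pi_\phi$ has two members. The only partition of $1$ is $(1)$, and by Theorem \ref{main1} only one member has a vector of that level.
\end{rem}

\appendix
\section{The Fourier transform and Hall--Littlewood polynomials}\label{appA}
This appendix proves the formula used in Lemma \ref{invert}. It is a form of Hironaka's functional equation for zeta functions of hermitian forms \cite{H1}. We include a proof because the signs matter.

Give the space of hermitian $N\times N$ matrices the pairing $\ee_F(\tr(XY))$ and the self-dual measure. The integral matrices form a self-dual lattice. Write $a^*={}^t\overline{a}$, and let $G$ act on functions by $(a\cdot g)(X)=g(a^{-1}X(a^*)^{-1})$. We keep the identification of Section \ref{sec.descent}, and we extend functions on $\Lambda_N$ to $\Z^N$ by symmetry. Let $\epsilon_1,\dots,\epsilon_N$ be the standard basis of $\Z^N$.

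\subsection{Three operators}
Hironaka's theorem \cite[Theorem 2]{H2} states that the spherical Hecke operators of $G$ act on $\RR_N$ exactly as the multiplications by elements of
\[
\RR_N'=\C[z_1^{\pm2},\dots,z_N^{\pm2}]^{\mathfrak{S}_N}.
\]
The Pieri rule \cite[III (3.2)]{Mac} reads
\begin{equation}\label{pieri}
(e_1g)(\mu)=\sum_jt^{1-j}g(\mu-\epsilon_j).
\end{equation}
Hecke operators and multiplications by elements of $\RR_N$ are finite difference operators. So they act on all functions on $\Lambda_N$, continuously for pointwise convergence.

We also need the adjoint of \eqref{pieri}. Write $m_k=m_k(\lambda)$, and take products over all $k\in\Z$. The hermitian $X$ with $X\oo_E^N=\varpi^\lambda\oo_E^N$ form a set of volume
\[
q^{-|\lambda|-2\sum_{i<j}\lambda_i}\prod_k\frac{(t^2;t^2)_{m_k}}{(t;t)_{m_k}}.
\]
Here the $k$-th fraction is the proportion of invertible hermitian matrices of size $m_k$ over $\F_{q^2}$. The $\GL_N(\oo_E)$-orbit of the lattice $\varpi^\lambda\oo_E^N$ has
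$q^{2\sum_{i<j}(\lambda_i-\lambda_j)}(t^2;t^2)_N/\prod_k(t^2;t^2)_{m_k}$ elements. So the matrices of type $\lambda$ have total volume
\[
\vol(\lambda)=q^{-|\lambda|-2n(\lambda)}(t^2;t^2)_N\Big/\prod_k(t;t)_{m_k}.
\]

Let $i$ be the first index of a maximal block of $m$ equal entries of $\lambda$, and let $\mu=\lambda+\epsilon_i$. The coefficient of $g(\lambda)$ in \eqref{pieri}, multiplied by $\vol(\mu)/\vol(\lambda)$, is then $-t^i(1-t^m)/(1-t)$. Therefore, for $g\in\RR_N$ and any function $\Phi$,
\begin{equation}\label{adjoint}
\sum_\mu\vol(\mu)(e_1g)(\mu)\Phi(\mu)=-\sum_\lambda\vol(\lambda)g(\lambda)\sum_it^i\Phi(\lambda+\epsilon_i).
\end{equation}

\subsection{The functional equation}
Put $\Gamma g(X)=\widehat{g}(X^{-1})$ and $\beta=\beta_N=-t^N$.

\begin{prop}\label{fourier}
For $g\in\RR_N$, we have $\Gamma g=g(\beta z)\,\Omega(\beta z)$.
\end{prop}
\begin{proof}
Let $\Sc$ be the subalgebra of those $f\in\RR_N$ such that $\Gamma(fg)=f(\beta z)\Gamma g$ for all $g\in\RR_N$. We show that $\Sc=\RR_N$.

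A change of variables gives $\Gamma(a\cdot g)=\beta^{2\,\ord\det a}\,a\cdot\Gamma g$. The Hecke operator of $a$ raises degrees by $2\,\ord\det a$. Hence $\RR_N'\subset\Sc$.

Next we show that $e_1\in\Sc$. Put
\[
\Gamma'g(X)=\int_{\M_N(\oo_E)}\widehat{g}(a^*X^{-1}a)\,da.
\]
This is the convolution of the bounded function $\Gamma g$ with the finite measure $\one_{\M_N(\oo_E)}da$. That measure has an inverse in the spherical Hecke algebra by M\"obius inversion \cite[V.4]{Mac}. So $\Gamma g$ is the product of $\Gamma'g$ with a fixed element of $\RR_N'$, and it suffices to prove $\Gamma'(e_1g)=\beta e_1\Gamma'g$.

From the Gauss sum $\int_{\oo_E}\ee_F(\varpi^{-k}a\overline{a})\,da=t^{\max(0,k)}$, we get
\[
\Gamma'g(\mu)=\sum_\lambda\vol(\lambda)\,g(\lambda)\,t^{\sum_{i,j}\max(0,\mu_j-\lambda_i)}.
\]
Let $A_i=\#\{j\mid\mu_j>\lambda_i\}$ and $B_j=\#\{i\mid\mu_j>\lambda_i\}$. By \eqref{pieri} and \eqref{adjoint}, the desired relation follows from
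\[
\sum_it^{i-A_i}=\sum_jt^{N+1-j-B_j}.
\]
To prove this, list all $\lambda_i$ and $\mu_j$ in decreasing order, putting $\lambda_i$ before $\mu_j$ in case of a tie. Read each $\lambda_i$ as a step up and each $\mu_j$ as a step down. The step $\lambda_i$ ends at height $i-A_i$, and the step $\mu_j$ starts at height $N+1-j-B_j$. The path returns to height $0$, so it crosses each unit interval upward as often as downward. Thus $e_1\in\Sc$.

The field $\C(z_1,\dots,z_N)$ is Galois over the fraction field of $\RR_N'$, with group $\{\pm1\}^N\rtimes\mathfrak{S}_N$. The stabilizer of $e_1$ is $\mathfrak{S}_N$. So for every $f\in\RR_N$ there is a nonzero $f'\in\RR_N'$ with $f'f\in\RR_N'[e_1]\subset\Sc$. Then
\[
f'(\beta z)\bigl(\Gamma(fg)-f(\beta z)\Gamma g\bigr)=0.
\]
Fourier transforms of elements of $\RR_N$ have compact support. Hence $\Gamma$ takes values in the ring of series $\sum_{k\leq k_0}f_k$ with $f_k\in\RR_N$ homogeneous of degree $k$. This ring is an integral domain, so $f\in\Sc$.

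It remains to compute $\Gamma1$. Since $\widehat{g}_0=g_0$, the function $\Gamma g_0$ is the sum of the $u_\mu$ with all $\mu_i\leq0$. For $\mu=(-\lambda_N,\dots,-\lambda_1)$ we have $u_\mu(z)=u_\lambda(t^{1-N}z^{-1})$. Therefore $\Gamma g_0=\prod_i(1-t^{1-N}z_i^{-1})^{-1}$. By dominated convergence over the homogeneous components of $g_0$, the relation $\Gamma(e_jg)=\beta^je_j\Gamma g$ holds also for $g=g_0$. As $1=\prod_i(1-z_i)\cdot g_0$, we conclude that
\[
\Gamma1=\prod_i\frac{1-\beta z_i}{1-t^{1-N}z_i^{-1}}=\Omega(\beta z).\qedhere
\]
\end{proof}

\end{document}
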